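\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\bQ}{\mathbb{Q}} \newcommand{\bZ}{\mathbb{Z}} \newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}} \newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}} \newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cD}{\mathcal{D}} \newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}} \newcommand{\cM}{\mathcal{M}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}} \newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\dv}{div}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

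\begin{document}
\title[Dessins d'Enfants: From Enumeration to Galois Orbits]
{Grothendieck's Dessins d'Enfants: From Enumeration to Large Galois Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we use the enumeration of dessins d'enfants to prove that their Galois orbits are typically large.
We treat the dessins with given genus and given numbers of faces and black vertices,
and the dessins that are the lattice points of a moduli space $\cM_{g,n}$.
Apart from a few planar cases where the orbits are bounded,
all but a proportion $O(d^{-c})$ of these dessins of degree $d$ have more than $d^c$ Galois conjugates,
whatever the degrees of the faces.
The main step is that their average height is $O(\log d)$.
We also determine the ribbon graphs whose subdivisions typically have large Galois orbits.
\end{abstract}

\maketitle

\section{Introduction}

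A dessin d'enfant can be looked at in two ways.
It is a bicolored graph on a surface, and so it can be counted.
It is also an algebraic curve over $\Qbar$ with a function on it,
and so it is moved by $\Gal(\Qbar/\bQ)$.

The first point of view is by now well understood.
By the work of Zograf \cite{Zog} and Kazarian-Zograf \cite{KZ},
the generating series of dessins is a KP tau-function satisfying Virasoro constraints.
Dessins also appear as the lattice points of the moduli spaces $\cM_{g,n}$ \cite{MP},
and Norbury \cite{Nor} showed that their number is governed by the intersection numbers
of the Witten Conjecture/Kontsevich Theorem \cite{Kon}.
Zhou \cite{Zhou} places the counting of dessins at the center of a web of such theories.
He points out that the arithmetic was the real aim of Grothendieck's program \cite{Gro},
and expresses the hope that the two sides of the subject will be brought together.
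In this paper we make the enumerative side prove a theorem about the arithmetic side.

Each of these enumerations counts a finite Galois-stable set.
The first arithmetic question about such a set is how large its orbits are,
or equivalently, what the degrees of the fields of moduli are.
In computed examples the orbits tend to be about as large as the known invariants allow.
The known theorems are of a different kind.
The Galois action is faithful \cite{Sch}, so large orbits exist,
but this says nothing about a typical dessin.
Reduction modulo $p$ gives lower bounds when the degree is a prime $p$ \cite{Zap},
or when $p$ divides the order of the monodromy group exactly once \cite{Wew}.

The work closest to ours is that of Pakovich \cite{Pak}.
He attached to a plane tree a torsion point on a hyperelliptic Jacobian.
When the Jacobian is an elliptic curve,
he deduced lower bounds for the degree of the field of moduli from the uniform bounds for torsion.
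Two things stand in the way of a general result.
The point attached to a general dessin is not a torsion point:
one has only a linear relation among several points.
Moreover, the known bounds for torsion in higher dimension, and for linear relations,
depend on the height of the curve.
The general bound $O(gd^5)$ of Javanpeykar \cite{Jav}
for the Faltings height of a Belyi curve of genus $g$ and degree $d$ is far too large for this purpose.

We obtain the following results.
In the first two, the genus $g$ and the number $n$ of faces are fixed,
the degrees of the faces are prescribed arbitrarily, and the degree $d$ tends to infinity.
\begin{itemize}
\item[(a)] Consider the dessins with a fixed number $k$ of black vertices, where $4g+k+n\geq 4$.
They are counted by one coefficient of the free energy of the dessin tau-function.
Their average height is $O(\log d)$,
and all but a proportion $O(d^{-c})$ of them have more than $d^c$ Galois conjugates
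(Theorem \ref{thm:Tau}).
\item[(b)] The same holds for the lattice points of $\cM_{g,n}$ whenever $\dim \cM_{g,n}>0$
(Theorem \ref{thm:Lattice}).
\item[(c)] Take any ribbon graph without bivalent vertices and subdivide each edge into at most $L$ parts.
Almost all of the resulting dessins have more than $L^c$ conjugates,
unless the graph is planar and has either one vertex, or two vertices both of odd valence.
In these two cases all the orbits are bounded (Theorem \ref{thm:Dichotomy}).
\end{itemize}
Here $c>0$ depends only on the fixed data.
The sets in question have polynomial size,
so the orbit of a typical dessin is at least a fixed power of the number of all the dessins in the set.
No condition is put on the prime factors of $d$.
To our knowledge, outside special cases such as those recalled above,
it was not known that the size of a typical orbit tends to infinity.

The idea is as follows.
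These dessins are solutions of one linear equation with large integer coefficients
in a family of commutative algebraic groups.
We show that the sum of the heights of all the solutions is $O(d^e\log d)$,
where $e$ is the first Betti number of the group.
The unipotent part of the group costs only the logarithm.
The enumerative theory says that the number of dessins is of order $d^e$, with the same exponent.
Dividing one by the other, we see that a typical dessin has a very small height.
We then show that very few solutions can have both a small height and a small degree.

Playing an upper bound for heights against lower bounds from transcendence theory
is a familiar strategy in the theory of unlikely intersections \cite{BMZ, MZ}.
Torsion points on a fixed commutative algebraic group are known to have at most logarithmic height \cite{Coh}.
What is needed here is a bound in families, with the correct exponent,
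for a subvariety that moves with the coefficients of the equation.
The earlier results that we use are:
(1) The induction formula for heights of cycles \cite{BGS, CLT}.
(2) Polynomial bounds for torsion and small points on abelian varieties \cite{GR1, BG, GR2}.
(3) Masser's bound for the generators of a lattice of relations \cite{Mas}.
(4) Norbury's count of lattice points \cite{Nor}.

Here is the plan of the paper.
Section 2 collects the preliminaries.
In Section 3 we state the general theorem on families of algebraic groups.
We apply it to the dessin tau-function in Section 4,
and to clean dessins and lattice points in Section 5.
Section 6 discusses what remains open.
The general theorem is proved in the Appendix.

\section{Preliminaries}

In this Section we fix the notation and state the results on heights that will be needed.

\subsection{Dessins and their Galois orbits}

A dessin $\Gamma$ of degree $d$ is the isomorphism class of a pair $(X,f)$,
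where $X$ is a connected smooth projective curve over $\Qbar$
and $f:X\to\bP^1$ has degree $d$ and is unramified outside $0,1,\infty$.
The black vertices lie over $0$, the white vertices over $1$, and the faces over $\infty$.
The faces are labelled.
We write $\orb(\Gamma)$ for the size of the Galois orbit of $\Gamma$,
which is the degree of its field of moduli.
Forgetting the labels of the $n$ faces divides it by at most $n!$.
There are finitely many dessins of each degree.

\subsection{Heights}

Varieties are reduced and quasi-projective over a number field, possibly reducible,
and come with a fixed projective embedding.
For a point $x$ over $\Qbar$, denote by $h(x)$ its absolute logarithmic Weil height
and by $\bQ(x)$ its field of definition.
The letters $C$ and $c$ denote positive constants that depend only on the fixed data
and may change from line to line.
For any morphism $\phi$ of varieties one has
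\be \label{eqn:Morphism}
h(\phi(x))\leq C(1+h(x)).
\ee
For an abelian scheme $\cA\to S$, the stable Faltings heights of the fibers satisfy
\be \label{eqn:Faltings}
h_F(\cA_x)\leq C(1+h(x)).
\ee
This follows from \eqref{eqn:Morphism}, Zarhin's trick,
and the comparison of $h_F$ with a Weil height on the Siegel moduli space \cite[Chapter V]{FC}.

For each class of dessins below we will specify a bounded number of marked points on $X$.
The {\em height} $h(\Gamma)$ is the height of the marked curve as a point of the coarse moduli space.
By \eqref{eqn:Morphism}, neither the embedding of this space nor the numbering of the marked points
matters for our estimates.
The Faltings height of $X$ is at most $C(1+h(\Gamma))$.

\subsection{Small points and linear relations}

Let $K$ be a number field.
On an abelian variety $A$ over $K$ with a symmetric ample line bundle $L$, put $|P|=\hat h_L(P)^{1/2}$,
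where $\hat h_L$ is the N\'eron-Tate height.
On $A=\Gm$ put $|P|=h(P)$.

\begin{thm}[\cite{GR1, BG, GR2}; \cite{Dob} for $\Gm$] \label{thm:Small}
Let $\Delta=\max(2,[K:\bQ],h_F(A))$, the last entry being omitted for $\Gm$.
There is a constant $\kappa$, depending only on $\dim A$ and $\deg L$,
such that $A(K)$ has at most $\Delta^\kappa$ torsion points,
and $|P|\geq\Delta^{-\kappa}$ for every other $P\in A(K)$.
\end{thm}

\begin{thm}[\cite{Mas}] \label{thm:Masser}
Suppose that $A(K)$ has $\tau$ torsion points and that $|P|\geq\epsilon>0$ for all its other points.
Let $P_1,\dots,P_\nu\in A(K)$ satisfy $|P_i|\leq N$, where $N\geq\epsilon$.
Then the lattice $\{a\in\bZ^\nu:\sum a_iP_i=0\}$ is generated by vectors
whose entries have absolute value at most $\nu^{\nu-1}\tau(N/\epsilon)^{\nu-1}$.
\end{thm}

We write $\|a\|=\sum|a_i|$.
A sublattice of $\bZ^\nu$ generated by vectors of norm at most $T$
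has a basis of vectors of norm at most $\nu T$ \cite[Chapter V]{Cas}.

\subsection{Differentials of the third kind} \label{sec:Third}

Let $Y$ be a connected smooth projective curve with $s$ pairs of points $(z_j',z_j'')$.
Consider line bundles of degree zero on $Y$ with a holomorphic connection
and, for each $j$, an isomorphism between the fibers at $z_j'$ and $z_j''$.
Their isomorphism classes form a commutative algebraic group,
which is an extension of the Jacobian by $\Gm^s\times H^0(Y,\Omega^1)$.
It is the fiber product, over the Jacobian, of the universal vector extension \cite{MM}
and $s$ extensions by $\Gm$.
The construction works in families.

Let $\eta$ be a differential with at most simple poles, away from the $z_j',z_j''$,
whose residue divisor $D$ has integer coefficients.
It defines a point $[\eta]$ of this group.
The line bundle is $\cO(D)$, the connection is $\nabla 1=\eta\cdot 1$,
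and the fibers are identified by means of the section $1$.
The map $\eta\mapsto[\eta]$ is additive,
and on holomorphic differentials it is the inclusion of $H^0(Y,\Omega^1)$.
A trivialization is a flat section $\Phi^{-1}\cdot 1$ compatible with the identifications, so
\be \label{eqn:Trivial}
[\eta]=0 \iff \eta=\frac{d\Phi}{\Phi}
\text{ for some $\Phi$ with $\Phi(z_j')=\Phi(z_j'')$ for all $j$}.
\ee

\section{Linear Equations in Families of Commutative Algebraic Groups}

In this Section we state the theorem on which everything else rests,
and translate it into a statement about logarithmic differentials.

\subsection{The general theorem}

Let $S$ be a variety, and let
\[
0\to\Gm^s\times\cV\to\cG\to\cA\to 0
\]
be an extension of commutative group schemes over $S$,
where $\cV$ is a vector bundle and $\cA$ is an abelian scheme of relative dimension $m$.
Put
\[
e=2m+s.
\]
Fix sections $Q_1,\dots,Q_\nu$ of $\cG$, a section $w$ of $\cV$, and a morphism $\beta:S\to\bA^\nu$.
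For $b\in\bZ^\nu$ define
\be \label{eqn:Zb}
Z(b)=\biggl\{x\in S(\Qbar):\ \beta(x)=b,\ \ \sum_{i=1}^\nu b_iQ_i(x)=w(x)\biggr\}.
\ee

\begin{thm} \label{thm:Main}
There is a constant $C$ such that the following holds
whenever $Z(b)$ is finite and $d\geq\max(2,\|b\|)$.

{\rm (i)} One has
\[
\#Z(b)\leq Cd^e,\qquad \sum_{x\in Z(b)}h(x)\leq Cd^e\log d.
\]

{\rm (ii)} For all $D,H\geq2$, at most $(DH)^C$ points $x\in Z(b)$ satisfy
$[\bQ(x):\bQ]\leq D$ and $h(x)\leq H$.
\end{thm}

We prove this in the Appendix.
Note that neither $\dim S$ nor the rank of $\cV$ enters the exponent in (i),
and that the bound in (ii) does not depend on $b$.

\begin{cor} \label{cor:Degree}
If $e\geq1$, there is $c>0$ such that, for $b$ and $d$ as above,
at most $Cd^{e-c}$ points $x\in Z(b)$ satisfy $[\bQ(x):\bQ]\leq d^c$.
\end{cor}

\begin{proof}
By (i), at most $Cd^{e-2c}\log d$ points have $h(x)>d^{2c}$.
By (ii), at most $(4d^{3c})^C$ of the others have degree at most $d^c$.
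Choose $c\leq 1/2$ so that $3cC\leq1/2$.
\end{proof}

\subsection{Families of logarithmic differentials}

Let $Y\to S$ be a family of connected smooth projective curves, with the following data:
\begin{itemize}
\item a relative differential $\omega$ with simple poles along some disjoint sections;
\item linearly independent integer combinations $D_1,\dots,D_\nu$ of these sections, each of degree zero,
such that the residue divisor of $\omega$ is $\sum\beta_iD_i$ for some functions $\beta_i$ on $S$;
\item $s$ pairs of sections $(z_j',z_j'')$ that avoid the poles;
\item an abelian subscheme $\cA$ of the Jacobian, of relative dimension $m$,
that contains the classes of the $D_i$.
\end{itemize}

\begin{prop} \label{prop:Diff}
Theorem \ref{thm:Main} and Corollary \ref{cor:Degree} hold, with $e=2m+s$,
for the set $Z(b)$ of points $x\in S(\Qbar)$ such that $\beta(x)=b$ and
$\omega_x=d\Phi/\Phi$ for a function $\Phi$ on $Y_x$ with $\Phi(z_j')=\Phi(z_j'')$ for all $j$.
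\end{prop}

\begin{proof}
Covering $S$ by finitely many open sets, we may assume that it is affine.
Then there are relative differentials $\eta_i$ with simple poles and residue divisors $D_i$,
and $w=\sum\beta_i\eta_i-\omega$ is holomorphic.
Let $\cG$ be the preimage of $\cA$ in the group of \S\ref{sec:Third}, and let $Q_i=[\eta_i]$.
If $\beta(x)=b$, then $[\omega_x]=\sum b_iQ_i(x)-w(x)$.
By \eqref{eqn:Trivial}, the set in question is the set \eqref{eqn:Zb}.
\end{proof}

\section{Galois Orbits of the Dessins Counted by the Dessin Tau-Function}

In this Section we treat the dessins that contribute to one coefficient of the dessin free energy.

\subsection{The coefficients of the free energy}

Let $\mu=(\mu_1,\dots,\mu_n)$ be positive integers with sum $d$.
Denote by $\cD_{g,k}(\mu)$ the set of dessins of genus $g$ with $k$ black vertices
and faces of degrees $\mu_i$.
They have $l=d+2-2g-k-n$ white vertices,
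and their weighted count is the number $N_{k,l}(\mu)$ of \cite{KZ, Zhou}.
We mark the faces, the black vertices, and the white vertices $z_1,\dots,z_r$ of valence at least $2$.
The valences $v_j$ of the latter satisfy
\be \label{eqn:Valences}
\sum_{j=1}^r(v_j-1)=2g-2+k+n=:r_0.
\ee

Here is an example with $(g,k,n)=(0,3,1)$.
Let $\zeta\neq1$ satisfy $\zeta^a=1$, and put
\[
f(x)=\biggl(\frac{x^3-3x+t}{t-2}\biggr)^a,\qquad t=2\,\frac{\zeta+1}{\zeta-1}.
\]
This dessin has degree $3a$, and its field of moduli is $\bQ(\zeta+\zeta^{-1})$.
For most $\zeta$ this field is large, but for $\zeta=-1$ it is $\bQ$.
So one must allow exceptions in arbitrarily large degree.

From now on assume $4g+k+n\geq4$.
This excludes only the cases $g=0$, $k+n\leq3$,
where $f$ is a constant multiple of $x^a(1-x)^b$ with $a,b\in\bZ$ and the orbits are trivial.
Put $\rho=4g-4+2k+n$.

\begin{prop} \label{prop:Count}
For large $d$ one has $\#\cD_{g,k}(\mu)\geq cd^{\rho}$, uniformly in $\mu$.
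\end{prop}

\begin{proof}
We may assume $\mu_1\geq d/n$.
Take a ribbon graph of genus $g$ with one face and $k$ black vertices,
and add $n-1$ loops, each bounding a new face with one corner.
The result has $r_0$ edges, and its first face has $2r_0-(n-1)=\rho+1$ corners.
Put a white vertex in the middle of each edge.
Then attach white leaves in the black corners until the $i$-th face has degree $\mu_i$.
This can be done in $\binom{\mu_1-1}{\rho}$ ways.
The graph has at most $2r_0$ automorphisms, so each dessin is obtained at most $2r_0$ times.
\end{proof}

\subsection{Dessins as logarithmic differentials} \label{sec:Abelian}

Fix integers $N\geq2$, $r\geq1$ and $v_1,\dots,v_r\geq2$ with $\sum(v_j-1)=2g-2+N$.
Using level structures, choose a variety $M$ over $\bQ$ that is a finite \'etale cover of $\cM_{g,N+r}$.
Let $S$ be the variety over $\bQ$ whose points are the points $(X,p_1,\dots,p_N,z_1,\dots,z_r)$ of $M$,
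together with a differential $\omega$ such that
\[
\dv\omega=\sum_{j=1}^r(v_j-1)z_j-\sum_{i=1}^Np_i.
\]
It is locally closed in the vector bundle over $M$ with fibers $H^0(X,\Omega^1(\sum p_i))$.
We take $Y=X$, the divisors $D_i=p_i-p_N$ for $i<N$,
the pairs $(z_j,z_r)$ for $j<r$, and the whole Jacobian.
Then
\be \label{eqn:e-Abelian}
e=2g+r-1.
\ee

Every $Z(b)$ is finite.
Indeed, at a point of $Z(b)$ we can normalize $\Phi$ so that it equals $1$ at all the zeros of $\omega$.
Then $\Phi$ is a Belyi function of degree at most $\|b\|$,
and all the marked points lie over $0,1,\infty$.
This leaves finitely many possibilities.
Hence Proposition \ref{prop:Diff} applies.

\subsection{Heights and Galois orbits}

\begin{thm} \label{thm:Tau}
Fix $g\geq0$ and $k,n\geq1$ with $4g+k+n\geq4$.
There are $c,C>0$ such that for every $\mu$ with sufficiently large sum $d$,
\[
\frac{1}{\#\cD_{g,k}(\mu)}\sum_{\Gamma\in\cD_{g,k}(\mu)}h(\Gamma)\leq C\log d,
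\]
and
\[
\frac{\#\{\Gamma\in\cD_{g,k}(\mu):\ \orb(\Gamma)\leq d^c\}}{\#\cD_{g,k}(\mu)}\leq Cd^{-c}.
\]
\end{thm}

\begin{proof}
Since $r_0\geq2$, we have $r\geq 1$.
There are boundedly many solutions $(v_j)$ of \eqref{eqn:Valences}.
Each gives a variety $S$ as in \S\ref{sec:Abelian}, with $N=k+n$.
By \eqref{eqn:e-Abelian}, its exponent is at most $e_0=4g-3+k+n$, and $e_0\geq1$.

Given $\Gamma=(X,f)$, number its marked vertices, choose a point of $M$ above the marked curve,
and put $\omega=df/f$.
This gives a point $x_\Gamma\in Z(b)$.
Up to sign, the entries of $b$ are valences of black vertices and degrees of faces.
So $\|b\|\leq2d$, and for given $\mu$ there are at most $d^{k-1}$ vectors $b$.
The point $x_\Gamma$ determines $\Gamma$, because $f(z_1)=1$.

Only boundedly many points arise from $\Gamma$ by the above choices,
and the stabilizer of $\Gamma$ in the Galois group permutes them.
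Together with \eqref{eqn:Morphism} this gives
\be \label{eqn:Compare}
[\bQ(x_\Gamma):\bQ]\leq C\orb(\Gamma),\qquad h(\Gamma)\leq C(1+h(x_\Gamma)).
\ee

Now $e_0+k-1=\rho$.
By Theorem \ref{thm:Main}(i), the sum of the heights is at most $Cd^\rho\log d$,
and the families with $e<e_0$ contain at most $Cd^{\rho-1}$ of our dessins.
By Corollary \ref{cor:Degree}, the family with $e=e_0$ contains at most $Cd^{\rho-c}$ dessins
with $\orb(\Gamma)\leq d^c$.
Here we have decreased $c$ to absorb the constant in \eqref{eqn:Compare}.
It remains to divide by the bound of Proposition \ref{prop:Count}.
\end{proof}

\begin{rmk}
The order $\log d$ cannot be improved in general.
The marked curve determines $\omega$ up to a scalar,
so it determines the point $(\mu_1:\dots:\mu_n)\in\bP^{n-1}$, by a map that is piecewise a morphism.
If $n\geq2$ and $\gcd(\mu_1,\dots,\mu_n)=1$, this point has height at least $\log(d/n)$.
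Then \eqref{eqn:Morphism} gives $h(\Gamma)\geq c\log d-C$ for every $\Gamma$.
\end{rmk}

\section{Clean Dessins, Metric Ribbon Graphs and Lattice Counting}

In this Section we carry out the same argument for clean dessins.
The Jacobian is replaced by a Prym variety.

\subsection{Subdivisions of a ribbon graph}

Let $G$ be a connected ribbon graph of genus $g$ with $E\geq1$ edges,
$n$ labelled faces, and $V$ vertices of valences $v_j\neq2$.
For $\ell\in\bZ_{>0}^E$, divide each edge into the number of edges prescribed by $\ell$.
Color all vertices black, and put a white vertex in the middle of each new edge.
The result is a clean dessin $\Gamma(G,\ell)$.
The degrees $b=(b_1,\dots,b_n)$ of its faces are the perimeters of the metric ribbon graph $(G,\ell)$,
and its degree is $\|b\|$.
We mark the faces $p_i$ and the vertices $z_j$ of $G$.

Call $G$ {\em colorable} if its faces can be colored in two colors
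so that the two sides of each edge have different colors.
The linear map $\ell\mapsto b$ is the unsigned incidence matrix of the dual graph.
Its rank is $n-1$ if $G$ is colorable, and $n$ otherwise.
By Euler's formula, the dimension of its kernel is
\be \label{eqn:eG}
e(G)=\begin{cases}2g-1+V,&\text{if $G$ is colorable},\\ 2g-2+V,&\text{otherwise}.\end{cases}
\ee

\begin{prop} \label{prop:Graph}
Fix $G$, and let $d\geq\max(2,\|b\|)$.
There are at most $Cd^{e(G)}$ dessins $\Gamma(G,\ell)$ with perimeters $b$.
Each has at most $Cd^{e(G)}$ conjugates,
and the sum of their heights is at most $Cd^{e(G)}\log d$.
If $e(G)\geq1$, at most $Cd^{e(G)-c}$ of them have $\orb(\Gamma)\leq d^c$.
\end{prop}

\begin{proof}
For $\Gamma(G,\ell)=(X,f)$ consider, as in \cite{MP}, the quadratic differential
\[
q=\frac{(df)^2}{f(f-1)}.
\]
A local computation gives
\be \label{eqn:Div-q}
\dv q=\sum_{j=1}^V(v_j-2)z_j-2\sum_{i=1}^np_i,
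\ee
and the leading term of $q$ in a local coordinate $t$ at $p_i$ is $b_i^2(dt/t)^2$.
Put
\[
y=\frac{df}{\sqrt q},\qquad F=2f-1+2y.
\]
Then $y^2=f(f-1)$, and
\be \label{eqn:F}
\frac{dF}{F}=\sqrt q,\qquad f=\frac{F+F^{-1}+2}{4},\qquad F=-1\text{ above each }z_j.
\ee
The function $y$ has two single-valued branches on each face,
distinguished by $y\sim\pm f$ at the pole, and crossing an edge exchanges them.
So $q$ is a square on $X$ if and only if $G$ is colorable.

Suppose that $G$ is colorable.
Then $(X,\sqrt q)$ gives a point $x_\Gamma$ of the family of \S\ref{sec:Abelian}
with $N=n$, $r=V$, and the numbers $v_j/2$ in place of the $v_j$.
By \eqref{eqn:F} it lies in one of the sets $Z(\pm b_1,\dots,\pm b_{n-1})$.
The exponent \eqref{eqn:e-Abelian} equals $e(G)$.

Suppose that $G$ is not colorable.
Let $M$ be a variety over $\bQ$ that is a finite \'etale cover of $\cM_{g,n+V}$.
Consider the variety of points of $M$ together with a quadratic differential $q$ satisfying \eqref{eqn:Div-q}.
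Such a $q$ is a section of the square of the line bundle
\[
\Omega^1\Bigl(\sum p_i-\sum\lfloor v_j/2-1\rfloor z_j\Bigr),
\]
with simple zeros exactly at the vertices of odd valence.
Its square root therefore defines a smooth family of double covers $Y\to X$.
Let $\sigma$ be the covering involution.
Restrict to the open and closed subset where $Y$ is connected.
Then pass to the finite \'etale cover on which the two preimages $p_i^\pm$ of each $p_i$,
and the two preimages $z_j^\pm$ of each vertex of even valence, are ordered.
Call the result $S$.

Let $\omega=2\sqrt q$, let $\beta_i$ be the residue of $\sqrt q$ at $p_i^+$, and let
\[
D_i=2(p_i^+-p_i^-)=(1-\sigma)(p_i^+-p_i^-).
\]
The classes of the $D_i$ lie in the Prym scheme $\cA$, which is the image of $1-\sigma$ in the Jacobian of $Y$.
We take the pairs $(z_j^+,z_j^-)$.
If there are $s$ vertices of even valence, the Riemann-Hurwitz formula gives $m=g-1+(V-s)/2$.
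Hence
\[
2m+s=2g-2+V=e(G).
\]
By \eqref{eqn:F}, the dessin gives a point $x_\Gamma\in Z(b)$, with $\Phi=F^2$.

Let us check that this $Z(b)$ is finite.
At any of its points, $\Phi\cdot\sigma^*\Phi$ is constant because $\sigma^*\omega=-\omega$,
and we normalize the constant to be $1$.
Then $\Phi^2=1$ at the fixed points of $\sigma$, and also at the $z_j^\pm$, since $\Phi(z_j^+)=\Phi(z_j^-)$.
These points include all the zeros of $\omega$.
So $(\Phi+\Phi^{-1}+2)/4$ is a Belyi function on $X$ of degree $2\|b\|$.
It determines $q$, and all the marked points lie over $0,1,\infty$.
This leaves finitely many possibilities.

In both cases $x_\Gamma$ determines $\Gamma$ by \eqref{eqn:F}, compatibly with the Galois action,
and \eqref{eqn:Compare} holds for the same reason as before.
The sets $Z(b)$ are Galois-stable, so their cardinalities also bound $\orb(\Gamma)$.
All the assertions now follow from Proposition \ref{prop:Diff}.
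\end{proof}

\subsection{The graphs with large Galois orbits}

\begin{thm} \label{thm:Dichotomy}
Let $G$ be a connected ribbon graph with $E\geq1$ edges and no bivalent vertices.

{\rm (i)} Suppose that $G$ is planar and has either one vertex, or two vertices both of odd valence.
Then $\orb(\Gamma(G,\ell))$ is bounded independently of $\ell$.

{\rm (ii)} In every other case there are $c,C>0$ such that $\orb(\Gamma(G,\ell))>L^c$
for all but at most $CL^{E-c}$ of the vectors $\ell\in\{1,\dots,L\}^E$.
\end{thm}

\begin{proof}
A planar graph is colorable if and only if all its valences are even.
So by \eqref{eqn:eG} the graphs in (i) are exactly those with $e(G)=0$,
and (i) follows from Proposition \ref{prop:Graph}.
For (ii), apply that Proposition with $d=2EL$.
The vectors $b$ that occur lie in a subspace of dimension $E-e(G)$,
so there are at most $CL^{E-e(G)}$ of them.
Each dessin comes from at most $2E$ vectors $\ell$.
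\end{proof}

\subsection{Lattice points of the moduli space of curves}

Let $m_0=3g-3+n\geq1$, and let $b\in\bZ_{>0}^n$ have even sum $d$.
Denote by $\cL_{g,n}(b)$ the set of clean dessins of genus $g$
without univalent vertices and with faces of degrees $b_i$.
These are the dessins $\Gamma(G,\ell)$ with perimeters $b$,
where $G$ runs over the finitely many ribbon graphs of type $(g,n)$ with all valences at least $3$.

For such a dessin, $-q$ is a Strebel differential.
By Strebel's uniqueness theorem, the map $\Gamma\mapsto(X,p_1,\dots,p_n)$ is injective on $\cL_{g,n}(b)$
\cite{MP, Nor}.
Its image is the set of {\em lattice points} of $\cM_{g,n}$,
and $\orb(\Gamma)$ is the degree over $\bQ$ of the corresponding point of the coarse moduli space.

Let $N_{g,n}(b)$ be the number of elements of $\cL_{g,n}(b)$,
each weighted by the inverse of the order of its automorphism group.
Norbury \cite{Nor} proved that it is a polynomial of degree $m_0$ in the $b_i^2$
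on each parity class, and that
\be \label{eqn:Norbury}
N_{g,n}(b)=\frac{1}{2^{5g-6+2n}}\sum_{a_1+\dots+a_n=m_0}
\langle\tau_{a_1}\cdots\tau_{a_n}\rangle_g\prod_{i=1}^n\frac{b_i^{2a_i}}{a_i!}+O(d^{2m_0-2}).
\ee

\begin{thm} \label{thm:Lattice}
Fix $g\geq0$ and $n\geq1$ with $3g-3+n\geq1$.
There are $c,C>0$ such that for every $b$ with sufficiently large even sum $d$,
\[
\frac{1}{\#\cL_{g,n}(b)}\sum_{\Gamma\in\cL_{g,n}(b)}h(\Gamma)\leq C\log d,
\]
and
\[
\frac{\#\{\Gamma\in\cL_{g,n}(b):\ \orb(\Gamma)\leq d^c\}}{\#\cL_{g,n}(b)}\leq Cd^{-c}.
\]
\end{thm}

\begin{proof}
The intersection numbers in \eqref{eqn:Norbury} are nonnegative,
and $\langle\tau_{m_0}\tau_0^{n-1}\rangle_g=1/(24^gg!)$.
Since some $b_i$ is at least $d/n$, we get for large $d$
\be \label{eqn:Lower}
\#\cL_{g,n}(b)\geq N_{g,n}(b)\geq cd^{2m_0}.
\ee

For each graph $G$ we have $\sum(v_j-2)=4g-4+2n$.
If $G$ is not colorable, then $V\leq4g-4+2n$, and so $e(G)\leq2m_0$.
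If it is colorable, then all $v_j\geq4$, so $V\leq2g-2+n$ and $e(G)\leq4g-3+n\leq2m_0$.

Now add up the bounds of Proposition \ref{prop:Graph} over $G$.
The graphs with $e(G)=0$ contribute boundedly many dessins.
Hence the sum of the heights is at most $Cd^{2m_0}\log d$,
and at most $Cd^{2m_0-c}$ dessins have $\orb(\Gamma)\leq d^c$.
Divide by \eqref{eqn:Lower}.
\end{proof}

\section{Conclusions and Prospects}

The same integer $e$ has appeared in two roles.
In the enumerative theory it is the dimension of a polytope whose lattice points are dessins.
In the arithmetic theory it is the first Betti number of an algebraic group,
and it controls the sum of the heights of these dessins.
Because the two agree, the positivity of the Witten-Kontsevich intersection numbers
has become a lower bound for the degrees of number fields.

There are three things that we have not proved.
First, our exponent $c$ is small, and it is far from what transitivity of the Galois action would give.
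Second, the constants depend on the dimension of the algebraic group.
So the method says nothing about a uniformly random plane tree,
or about a uniformly random dessin of degree $d$ and arbitrary genus.
Third, as $b$ is dilated the set of all lattice points becomes equidistributed with respect to Kontsevich's volume form,
but we do not know whether a single typical Galois orbit does.
Theorem \ref{thm:Lattice} is a necessary first step toward such a statement.

\appendix

\section{Proof of Theorem \ref{thm:Main}}

In this Appendix we cut out $Z(b)$ by explicit equations and apply an arithmetic B\'ezout inequality.
Each abelian dimension will cost a factor $d^2$, each copy of $\Gm$ a factor $d$,
and each copy of $\Ga$ a bounded factor.

\subsection{An arithmetic B\'ezout inequality}

Let $Z\subset\bA^M$ be an irreducible closed subvariety over $\Qbar$.
Denote by $\deg Z$ and $h(Z)$ the degree and the height of its closure in $\bP^M$.
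The height is taken with respect to $\cO(1)$,
with the metrics given at every place by the maximum of the coordinates.
It is nonnegative, and for a point it is the Weil height.

Let $\xi$ be a nonzero section of $\cO(\delta)$ on the normalization of the closure of $Z$,
everything being defined over a number field $K$.
The induction formula \cite{BGS, CLT} states that
\be \label{eqn:Induction}
h(\dv\xi)=\delta\,h(Z)+\sum_vn_v\int\log\|\xi\|_v\,d\mu_v.
\ee
Here $v$ runs over the places of $K$, $n_v=[K_v:\bQ_v]/[K:\bQ]$,
and $\mu_v$ is a positive measure of mass $\deg Z$ on the analytic space at $v$.

For a tuple $u$ write $|u|=\max|u_i|$.
We say that a tuple of regular functions on a closed subvariety of $\bA^M$
has {\em size at most $(\delta,\eta)$} if the following holds.
There are a number field of definition and numbers $c_v\geq1$, almost all equal to $1$,
with $\sum n_v\log c_v\leq\eta$, such that
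\be \label{eqn:Size}
|u(x)|\leq c_v\max(1,|x|)^\delta
\ee
for all points $x$ over $\Qbar$ and all absolute values on $\Qbar$ extending $v$.
Here $\delta$ is a positive integer, and we round up when necessary.
We do not require $u$ to be given by polynomials of degree $\delta$.

\begin{lem} \label{lem:Bezout}
Let $\cU$ be a set of regular functions on $Z$, each of size at most $(\delta,\eta)$.
Suppose that all the irreducible components $W$ of their common zero set have codimension at most $j$ in $Z$.
Then
\[
\sum_W\deg W\leq\delta^j\deg Z,\qquad
\sum_Wh(W)\leq\delta^j\Bigl(h(Z)+j\,\frac{\eta}{\delta}\deg Z\Bigr).
\]
\end{lem}

\begin{proof}
Consider first one function $u\neq0$.
Let $T_0=0$ be the hyperplane at infinity, and put $\xi=uT_0^\delta$.
By \eqref{eqn:Size} and the density of algebraic points, $\|\xi\|_v\leq c_v$.
In particular $\xi$ is bounded, so it has no poles on the normalization.
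Thus $\dv\xi$ is effective, and it contains all the components of $\{u=0\}$.
By \eqref{eqn:Induction}, these components have total degree at most $\delta\deg Z$
and total height at most $\delta h(Z)+\eta\deg Z$.

In general, start with the list consisting of $Z$, and repeat the following step $j$ times.
Keep each member on which all of $\cU$ vanishes.
For each other member choose a function in $\cU$ that does not vanish identically on it,
and replace the member by the components of the zero set of this function.
By the first paragraph, the final list satisfies the two inequalities.

Given $W$, follow a chain of members containing it.
Either the chain reaches a member on which $\cU$ vanishes, or it ends in codimension $j$.
In both cases its last member is $W$.
\end{proof}

\subsection{Reduction to an affine base}

We use noetherian induction on $S$.
By \eqref{eqn:Morphism}, the theorem does not depend on the projective embedding.
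So we may assume that $S$ is irreducible and replace it by any dense open subset.
We take $S$ to be closed in $\bA^M$, with coordinate ring $R$, and $\cV=\Ga^t$.

Embed the generic fiber of $\cA$ by the fourth power $L$ of a symmetric ample line bundle.
This embedding is projectively normal \cite{BL}.
One has $[2]^*L\cong L^4$,
and the pullback of $L\boxtimes L$ by $(P,P')\mapsto(P+P',P-P')$ is $L^2\boxtimes L^2$.
After shrinking $S$ we therefore have an embedding $\cA\subset\bP^N_S$,
with zero section $(1:0:\dots:0)$, such that:
\begin{itemize}
\item[(D)] doubling is given by quartic forms over $R$ without common zeros on $\cA$;
\item[(A)] there are biquadratic forms $B_{jk}$ over $R$ such that, for all $P,P'$ in the same fiber,
the matrix $(B_{jk}(P,P'))$ is a nonzero multiple of $(X_j(P+P')X_k(P-P'))$.
\end{itemize}
Fix a number field $K_0$ over which these data, and the finitely many choices made below, are defined.
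Let $P_i$ be the image of $Q_i$ in $\cA$.
For $a\in\bZ^\nu$ put
\[
W(a)=\Bigl\{x\in S:\ \sum a_iP_i(x)=0\Bigr\}.
\]
The zero section of $\cA$ is locally defined by $m$ equations.
So for any irreducible closed $Z\subset S$,
the components of $Z\cap W(a)$ have codimension at most $m$ in $Z$.

\subsection{Equations for the abelian part}

\begin{lem} \label{lem:Abelian}
If $T\geq\max(2,\|a\|)$, then $W(a)$ is the common zero set of functions on $S$
of size at most $(CT^2,CT^2)$.
\end{lem}

\begin{proof}
Say that a tuple in $R^{N+1}$ {\em represents} a section $P$ of $\cA$
if at each $x\in S$ it is either zero or a system of homogeneous coordinates of $P(x)$.
Let $\chi(P)$ be the least $\delta$ such that at every $x$
some representing tuple of size at most $(\delta,\delta)$ is nonzero.
It is finite, since $S$ is affine.

We can substitute representing tuples into the forms of (D), or into any column of the matrix in (A).
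This gives
\[
\chi(2P)\leq4\chi(P)+C,\qquad \chi(P+P')\leq2\chi(P)+2\chi(P')+C.
\]
Using the binary expansions of the $|a_i|$, write
\[
\sum a_iP_i=\sum_{k=0}^K2^kU_k,\qquad 2^K\leq T,
\]
where each $U_k$ is one of the finitely many sections $\sum\epsilon_iP_i$ with $\epsilon_i\in\{0,\pm1\}$.
The first inequality gives $\chi(2^kU_k)\leq C4^k$.
By the second, the values $\chi_k$ of $\chi$ on the partial sums satisfy $\chi_k\leq2\chi_{k-1}+C4^k$.
Hence $\chi_K\leq C4^K\leq CT^2$.
As equations we take the last $N$ entries of all the representing tuples of this size.
\end{proof}

\subsection{Equations for the linear part}

On $W(a)$ the section $\sum a_iQ_i$ takes its values in $\Gm^s\times\Ga^t$.
Denote its components by $R_1^{(a)},\dots,R_s^{(a)}$ and $u_1^{(a)},\dots,u_t^{(a)}$.

\begin{lem} \label{lem:Linear}
Let $T\geq\max(2,\|a\|)$.
On $W(a)$, each $R_j^{(a)}$ has size at most $(CT,CT)$,
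and each $u_j^{(a)}$ has size at most $(C,C\log T)$.
\end{lem}

\begin{proof}
The torsor $\cG\to\cA$ is locally trivial in the Zariski topology.
Choose finitely many forms of equal degree, without common zeros on $\cA$,
such that the torsor is trivial on the nonvanishing locus of each.
Their products with the coordinates define a second projective embedding of $\cA$ over $S$.
Over each of its coordinate charts $\cA_\alpha$ there is a section $\sigma_\alpha$ of $\cG\to\cA$.

Write the group law of $\Gm^s\times\Ga^t$ additively, and consider
\[
\gamma_{\alpha\alpha'\alpha''}(P,P')=\sigma_\alpha(P)+\sigma_{\alpha'}(P')-\sigma_{\alpha''}(P+P').
\]
It is a morphism to $\Gm^s\times\Ga^t$ from the graph of addition in
$\cA_\alpha\times_S\cA_{\alpha'}\times_S\cA_{\alpha''}$, which is an affine variety.
Hence its components, and the inverses of its multiplicative components,
are polynomials in $x$ and in the affine coordinates of $P$, $P'$, $P+P'$.

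Fix $x\in W(a)$ and an absolute value on $\Qbar$ extending a place $v$ of $K_0$.
For $P\in\cA_x$, let $\alpha(P)$ be the first index
at which the homogeneous coordinates of $P$ have maximal absolute value.
In this chart the affine coordinates of $P$ have absolute value at most $1$.
For $Q\in\cG_x$ above $P$, put $\lambda(Q)=Q-\sigma_{\alpha(P)}(P)$. Then
\be \label{eqn:Cocycle}
\lambda(Q+Q')=\lambda(Q)+\lambda(Q')+\gamma_{\alpha(P)\alpha(P')\alpha(P+P')}(P,P').
\ee
All the components of the last term, and the inverses of the multiplicative ones, are bounded by
\[
B=c_v\max(1,|x|)^C.
\]
Here $c_v\geq 1$ and $C$ depend only on finitely many fixed polynomials, and $c_v=1$ for almost all $v$.
The same argument gives such a bound for $\lambda(\pm Q_i(x))$ and $\lambda(0)$.

We may assume $a\neq0$.
The point $Q=\sum a_iQ_i(x)$ lies above $0\in\cA_x$, so $Q=\lambda(Q)-\lambda(0)$.
By \eqref{eqn:Cocycle}, $Q$ is a sum of $2\|a\|$ terms that satisfy the above bound.
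Therefore $|R_j^{(a)}(x)|\leq B^{2T}$.
Likewise $|u_j^{(a)}(x)|\leq B$ if $v$ is finite,
and $|u_j^{(a)}(x)|\leq2TB$ if $v$ is infinite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}(i)}

The set $Z(b)$ is cut out of $S$ in four stages:
\[
\begin{array}{l|c|c}
\text{equations}&\text{size $(\delta,\eta)$}&\text{codimension at most}\\ \hline
\beta_i=b_i&(C,\ C\log d)&\nu\\
\text{those of $W(b)$}&(Cd^2,\ Cd^2)&m\\
R_j^{(b)}=1&(Cd,\ Cd)&s\\
u_j^{(b)}=w_j&(C,\ C\log d)&t
\end{array}
\]
The sizes are given by Lemmas \ref{lem:Abelian} and \ref{lem:Linear}.
At each stage apply Lemma \ref{lem:Bezout} to every variety produced by the previous stage.
The product of the four factors $\delta^j$ is at most $Cd^{2m+s}$,
and in every row $\eta/\delta\leq C\log d$.
So the final varieties have total degree at most $Cd^e$ and total height at most $Cd^e\log d$.
Their union is the finite set $Z(b)$.
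This proves (i).

\subsection{Proof of Theorem \ref{thm:Main}(ii)}

Let $x\in Z(b)$ have degree at most $D$ and height at most $H$, and put $K=K_0(x)$.
Call a quantity {\em small} if it is at most $(DH)^C$.
Consider the lattice
\[
\Lambda_x=\Bigl\{a\in\bZ^\nu:\ \sum a_iQ_i(x)\in\Ga^t\Bigr\}.
\]
It contains $b$.
We claim that it has a basis of vectors of small norm.

By \eqref{eqn:Faltings}, $h_F(\cA_x)\leq CH$.
By (D), $h(2P)\leq4h(P)+CH$ for all $P\in\cA_x$,
and so $\hat h_L(P_i(x))\leq h(P_i(x))+CH\leq CH$.
Theorems \ref{thm:Small} and \ref{thm:Masser} now show that
the lattice $\Lambda^0$ of relations among the $P_i(x)$ has a small basis.

For $j=1,\dots,s$, let $\Lambda^j$ be the kernel of the homomorphism
\[
\Lambda^{j-1}\to K^*,\qquad a\mapsto R_j^{(a)}(x).
\]
Suppose that $\Lambda^{j-1}$ has a small basis.
By Lemma \ref{lem:Linear}, the images of the basis vectors have small height.
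The same two theorems, applied to $\Gm$, then show that $\Lambda^j$ has a small basis.
Since $\Lambda^s=\Lambda_x$, the claim follows.

Hence the number of lattices $\Lambda$ that occur as $\Lambda_x$ is small.
Fix one of them, together with a small basis.
It remains to show that the number of points $x\in Z(b)$ with $\Lambda_x\supset\Lambda$ is small.

Impose on $S$ the equations $\beta_i=b_i$.
Then impose, for each basis vector $a$, the equations of $W(a)$ and the equations $R_j^{(a)}=1$.
The bound for degrees in Lemma \ref{lem:Bezout} involves only $\delta$,
so the resulting varieties have small total degree, independently of $b$.
Since $b\in\Lambda$, these varieties lie in $W(b)$, and $R_j^{(b)}=1$ holds on them.
Thus the two expensive stages in the proof of (i) are not needed.
Only the equations $u_j^{(b)}=w_j$ are left, and for these $\delta\leq C$.
They multiply the total degree by a bounded factor,
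and what remains is the finite set in question.
This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{BL} C. Birkenhake, H. Lange, {\em Complex Abelian Varieties}, 2nd ed., Springer, 2004.

\bibitem{BMZ} E. Bombieri, D. Masser, U. Zannier,
{\em Intersecting a curve with algebraic subgroups of multiplicative groups},
Int. Math. Res. Not. 1999, no. 20, 1119--1140.

\bibitem{BG} V. Bosser, \'E. Gaudron,
{\em Logarithmes des points rationnels des vari\'et\'es ab\'eliennes},
Canad. J. Math. 71 (2019), 247--298.

\bibitem{BGS} J.-B. Bost, H. Gillet, C. Soul\'e,
{\em Heights of projective varieties and positive Green forms},
J. Amer. Math. Soc. 7 (1994), 903--1027.

\bibitem{Cas} J. W. S. Cassels, {\em An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CLT} A. Chambert-Loir, A. Thuillier,
{\em Mesures de Mahler et \'equidistribution logarithmique},
Ann. Inst. Fourier 59 (2009), 977--1014.

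\bibitem{Coh} P. B. Cohen, {\em Heights of torsion points on commutative group varieties},
Proc. London Math. Soc. 52 (1986), 427--444.

\bibitem{Dob} E. Dobrowolski,
{\em On a question of Lehmer and the number of irreducible factors of a polynomial},
Acta Arith. 34 (1979), 391--401.

\bibitem{FC} G. Faltings, C.-L. Chai, {\em Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem{GR1} \'E. Gaudron, G. R\'emond, {\em Polarisations et isog\'enies},
Duke Math. J. 163 (2014), 2057--2108.

\bibitem{GR2} \'E. Gaudron, G. R\'emond, {\em Nombre de petits points sur une vari\'et\'e ab\'elienne},
J. Inst. Math. Jussieu (2025).

\bibitem{Gro} A. Grothendieck, {\em Esquisse d'un programme},
in Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. 242, 1997.

\bibitem{Jav} A. Javanpeykar, {\em Polynomial bounds for Arakelov invariants of Belyi curves},
Algebra Number Theory 8 (2014), 89--140.

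\bibitem{KZ} M. Kazarian, P. Zograf,
{\em Virasoro constraints and topological recursion for Grothendieck's dessin counting},
Lett. Math. Phys. 105 (2015), 1057--1084.

\bibitem{Kon} M. Kontsevich,
{\em Intersection theory on the moduli space of curves and the matrix Airy function},
Comm. Math. Phys. 147 (1992), 1--23.

\bibitem{Mas} D. Masser, {\em Linear relations on algebraic groups},
in New Advances in Transcendence Theory, Cambridge Univ. Press, 1988, 248--262.

\bibitem{MZ} D. Masser, U. Zannier, {\em Torsion anomalous points and families of elliptic curves},
Amer. J. Math. 132 (2010), 1677--1691.

\bibitem{MM} B. Mazur, W. Messing,
{\em Universal Extensions and One Dimensional Crystalline Cohomology},
Lecture Notes in Math. 370, Springer, 1974.

\bibitem{MP} M. Mulase, M. Penkava,
{\em Ribbon graphs, quadratic differentials on Riemann surfaces, and algebraic curves defined over $\Qbar$},
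Asian J. Math. 2 (1998), 875--919.

\bibitem{Nor} P. Norbury, {\em Counting lattice points in the moduli space of curves},
Math. Res. Lett. 17 (2010), 467--481.

\bibitem{Pak} F. Pakovich,
{\em Combinatoire des arbres planaires et arithm\'etique des courbes hyperelliptiques},
Ann. Inst. Fourier 48 (1998), 323--351.

\bibitem{Sch} L. Schneps, {\em Dessins d'enfants on the Riemann sphere},
in The Grothendieck Theory of Dessins d'Enfants, London Math. Soc. Lecture Note Ser. 200, 1994.

\bibitem{Wew} S. Wewers, {\em Three point covers with bad reduction},
J. Amer. Math. Soc. 16 (2003), 991--1032.

\bibitem{Zap} L. Zapponi, {\em The arithmetic of prime degree trees},
Int. Math. Res. Not. 2002, no. 4, 211--219.

\bibitem{Zhou} J. Zhou, {\em Grothendieck's dessins d'enfants in a web of dualities}, arXiv:1905.10773.

\bibitem{Zog} P. Zograf, {\em Enumeration of Grothendieck's dessins and KP hierarchy},
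Int. Math. Res. Not. 2015, no. 24, 13533--13544.

\end{thebibliography}

\end{document}
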